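\documentclass[11pt]{article}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage{booktabs}
\usepackage{enumitem}
\usepackage[numbers,sort&compress]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\left\langle #1,#2\right\rangle}
\newcommand{\norm}[1]{\left\lVert #1\right\rVert}
\newcommand{\grad}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Gap}{\operatorname{Gap}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Kbar}{\overline K}
\newcommand{\hp}{\widehat p}
\newcommand{\Full}{\mathsf{Full}}
\newcommand{\Short}{\mathsf{Short}}
\newcommand{\Model}{\mathsf{Model}}
\DeclareMathOperator*{\argmin}{argmin}

\title{Optimal Matrix--Vector Complexity of Bilinear Games\\ in $\ell_p$--$\ell_q$ Geometry}
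\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to logarithmic factors, how many matrix--vector products a
deterministic method needs to solve a bilinear game between an $\ell_p$ ball
and an $\ell_q$ ball, for every fixed $1\le q\le p\le\infty$.  Let $K$ be the
norm of the bilinear form divided by the target duality gap $\eps$.  In high
dimension the complexity is $\widetilde\Theta(K)$ for $q>1$,
$\widetilde\Theta(K^{p/(p+1)})$ for $q=1$ and $p\ge2$, and
$\widetilde\Theta(K^{2/3})$ for $q=1$ and $p\le2$.  For every $p>2$ the upper
bound improves polynomially on the dimension-free rate given by smoothing.

In particular, box--simplex games and box-constrained $\ell_\infty$ regression
can be solved with $\widetilde O(1/\eps)$ products with $A$ and $A^\top$ alone,
and this is optimal.  Sherman's area-convexity method reaches the same rate but
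also multiplies by the entrywise absolute value of $A$; without that access,
smoothing gives $\widetilde O(1/\eps^2)$.  Our methods use power mirror maps
and bound only the accumulated residual between consecutive queried points.
They do not need to know the norm of $A$.
\end{abstract}

\section{Introduction}

How many times must one multiply by a matrix in order to solve the game that
it defines?  We consider
\begin{equation}\label{eq:game}
 \min_{x\in X}\max_{y\in Y}\ f(x,y),\qquad
 f(x,y):=\ip{y}{Ax-b}+\ip cx,
\end{equation}
where $X$ lies in the unit ball of $\ell_p^n$, $Y$ lies in the unit ball of
$\ell_q^m$, and $A$ is available only through the products $Ax$ and $A^\top y$.
This family contains zero-sum games, maximum-margin classification, and
regression with any pair of input and output $\ell_r$ norms.  Products are the
natural form of access when $A$ is a composition of operators or involves a
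linear solve.  Throughout the introduction the bilinear form has norm at most
one and, by symmetry, $q\le p$.

For $p\le2$, smoothing and mirror prox reach duality gap $\eps$ with
$\widetilde O(1/\eps)$ products \citep{Nesterov2005,Nemirovski2004}.  This is
optimal in the Euclidean case \citep{Nemirovsky1992,OuyangXu2021}.  It is not
optimal on the simplex: for $q=1$ and $p\in\{1,2\}$, Karmarkar, O'Carroll, and
Sidford obtained $\widetilde O(\eps^{-2/3})$ \citep{KOS2025,KOS2026}, matching
a lower bound of Kornowski and Shamir \citep{KornowskiShamir2025}.

For $p>2$ the situation is different.  The $\ell_p$ ball carries no strongly
convex regularizer of small range, and the dimension-free rate of smoothing
degrades to $\widetilde O(\eps^{-2})$ for a box against a simplex.  This loss
is known as the $\ell_\infty$ barrier.  Sherman overcame it for explicit
matrices \citep{Sherman2017}, using a regularizer built from the entrywise
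absolute value $|A|$.  Products with $A$ do not supply products with $|A|$.
These two lines of work therefore leave a basic question open: does the barrier
persist when the matrix is a black box, and what is the correct exponent for
general $(p,q)$?

We answer this question for deterministic methods in every geometry.
Table~\ref{tab:rates} lists the result.  The barrier disappears:
$\widetilde O(1/\eps)$ products always suffice.  A polynomially smaller number
suffices exactly when $q=1$ and $p<\infty$.

\begin{table}[ht]
\centering
\small
\caption{Products with $A$ and $A^\top$ needed for duality gap $\eps$, up to
factors polylogarithmic in $m,n,1/\eps$.  The middle column gives the best
earlier bounds known to us that have no polynomial dependence on dimension.
Every entry of the last column has a matching deterministic lower bound.}
\label{tab:rates}
\begin{tabular}{@{}lll@{}}
\toprule
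Geometry & Earlier upper bound & This paper\\
\midrule
$1<q\le p\le2$ & $\eps^{-1}$ \citep{Nemirovski2004} & $\eps^{-1}$\\
$1<q\le2<p\le\infty$ & $\eps^{-2p/(p+2)}$ \citep{Nesterov2005,NemirovskiiNesterov1985} & $\eps^{-1}$\\
$2<q\le p\le\infty$ & $\eps^{-pq/(p+q)}$ \citep{Nesterov2005,NemirovskiiNesterov1985} & $\eps^{-1}$\\
\addlinespace
$q=1$, $p\in\{1,2\}$ & $\eps^{-2/3}$ \citep{KOS2026} & $\eps^{-2/3}$\\
$q=1$, $1<p<2$ & $\eps^{-1}$ \citep{Nemirovski2004} & $\eps^{-2/3}$\\
$q=1$, $2<p<\infty$ & $\eps^{-2p/(p+2)}$ \citep{Nesterov2005,NemirovskiiNesterov1985} & $\eps^{-p/(p+1)}$\\
$q=1$, $p=\infty$ (box--simplex) & $\eps^{-2}$ \citep{Nesterov2005,NemirovskiiNesterov1985} & $\eps^{-1}$\\
\bottomrule
\end{tabular}
\end{table}

Our starting point is the treatment of $p>2$ by Yang and Yang
\citep{YangYang2026} in a different problem, that of making the gradient of a
smooth convex function small.  They use the mirror map $\norm{\cdot}_p^p/p$,
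which leaves in the energy inequality a mixed residual of either sign between
consecutive queried points.  They allow its negative part to accumulate and
balance the total against the weight of the method.  Because only finitely many
inequalities are needed, each can be tested during the run, and a failed test
identifies the guess that has to be revised.  We apply this approach to the
extragradient energy of a bilinear game, in two ways.

For general $(p,q)$, we estimate the accumulated residual as a whole.  Since
the same matrix appears at every step, Grothendieck's inequality bounds the sum
of the cross terms by the norms of the coordinatewise square functions of the
two trajectories.  We then construct regularizers whose dissipation pays for
these square functions.  Above two, we add a diagonal quadratic to the power
map.  Below two, we regularize at every dyadic time scale and show that the
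whole trajectory then lies under one vector of polylogarithmic norm.  Neither
regularizer uses the entries of $A$.

For $q=1$, we take much longer steps with the help of a model of the matrix.
Each of $T$ trials is allowed a residual of $-1/T$, and this condition is
tested.  Here the guess is a matrix instead of a smoothness constant, and a
failed test forces a bounded potential of that guess to increase.  For $p\ge2$
the budget $1/T$ permits steps of weight about $T^{1/p}$, which gives the rate
$T^{-1-1/p}$.

The paper makes three contributions.
\begin{enumerate}[leftmargin=2.2em]
\item An extragradient method with rate $\widetilde O(1/T)$ for all $p,q$,
including box--simplex games.  It uses only products with $A$ and $A^\top$,
separable regularizers, and nearly linear memory.
\item The rate $\widetilde O(T^{-1-1/\max\{p,2\}})$ for $q=1$.  This is new for
all finite $p\notin\{1,2\}$.
\item Matching deterministic lower bounds for all $p,q$, in dimension
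polynomial in $T$.
\end{enumerate}

\subsection*{Related work}

The earlier entries for $p>2$ in Table~\ref{tab:rates} come from smoothing the
maximum \citep{Nesterov2005} and applying the optimal method for
H\"older-smooth minimization in $\ell_p$ \citep{NemirovskiiNesterov1985}.  The
second step cannot be improved for general smooth objectives
\citep{GuzmanNemirovski2015}.  Area convexity avoids it for box--simplex games
\citep{Sherman2017}, and has since been simplified and extended
\citep{CohenSidfordTian2021,JambulapatiTian2023}; these methods multiply by
$|A|$.  For packing and covering programs, where $A=|A|$, Diakonikolas and
Kornowski recently obtained a width-independent $1/\eps$ rate
\citep{DiakonikolasKornowski2026}.  Recent results on nondual settings
\citep{Ouyang2026,MartinezRubioEtAl2026} gain speed when the feasible set and
the regularity are measured in different norms.  Here they are measured in the
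same norms.

The closest work is that of Karmarkar, O'Carroll, and Sidford
\citep{KOS2025,KOS2026}.  Two ideas that we use are theirs: refining a model of
$A$ whenever a step finds it inaccurate in local norms, and regularizing toward
several earlier points on a dyadic schedule.  Quasi-Newton proximal
extragradient methods also learn a model from rejected steps
\citep{JiangJinMokhtari2023}, and choosing the step weight according to the
size of the move goes back to Monteiro and Svaiter \citep{MonteiroSvaiter2012}.
Our rowwise potential for $p>2$ is the one behind the $p$-norm learning
algorithms \citep{GroveLittlestoneSchuurmans2001}.  Accumulated errors in power
geometry are also treated, for gradient minimization, in
\citep{PelleritiEtAl2026}.  We do not use the anti-diagonal transform that
appears in \citep{YangYang2026}.

Diagonal adaptive regularization is familiar from AdaGrad
\citep{DuchiHazanSinger2011}, and weights driven by the movement of the iterates
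appear in \citep{BachLevy2019,EneNguyenVladu2021}.  The square-function form of
Grothendieck's inequality is due to Krivine \citep{Krivine1974,Pisier2012}.
When $p,q\ge2$, Grothendieck's theorem provides a single diagonal Euclidean
geometry in which the game is well scaled, so that case is close in spirit to
the diagonal methods just cited.  When $q<2<p$ the useful geometry depends on
the current iterate, and the envelope estimate of Section~\ref{sec:below} is
what lets us handle this.

\paragraph{Organization}
Section~\ref{sec:models} defines the model, proves the lower bound, and states
the main theorem.  Section~\ref{sec:energy} records the energy inequality.
Sections~\ref{sec:below} and~\ref{sec:above} construct the regularizers, and
Sections~\ref{sec:general} and~\ref{sec:one} give the two solvers.
Section~\ref{sec:global} completes the proof, and
Section~\ref{sec:conclusion} concludes.

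\section{Oracle model, lower bound, and main result}
\label{sec:models}

For $1\le r\le\infty$, let $r^*$ be the conjugate exponent and $B_r$ the unit
ball of $\ell_r$.  Powers, products, and maxima of vectors are taken
coordinatewise.

\subsection{The matrix--vector model}

A method is given nonempty compact convex sets $X\subseteq B_p\subset\R^n$ and
$Y\subseteq B_q\subset\R^m$, and the vectors $b,c$ in \eqref{eq:game}.  A
\emph{query} at an arbitrary $(x,y)\in\R^n\times\R^m$ returns $(Ax,A^\top y)$.
Only queries are counted, and computation with known data is exact.  Put
\[
 \norm A_{p,q}:=\max_{x\in B_p,\,y\in B_q}\ip y{Ax},\qquad
 \Gap(x,y):=\max_{y'\in Y}f(x,y')-\min_{x'\in X}f(x',y).
\]
The goal is a point of $Z:=X\times Y$ with gap at most $\eps$.  Exchanging the
players if necessary, we assume $q\le p$, and we define
\begin{equation}\label{eq:gamma}
 \hp:=\max\{p,2\},\qquad
 \gamma:=\begin{cases}1,&q>1,\\ 1+1/\hp,&q=1.\end{cases}
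\end{equation}

\subsection{A lower bound in every geometry}

The hard instance is the usual bidiagonal chain with a resisting oracle
\citep{Nemirovsky1992,OuyangXu2021,KornowskiShamir2025}.  Rotations do not
preserve $\ell_p$ norms, so we hide the chain with bounded multipliers instead.

\begin{theorem}[Deterministic lower bound]\label{thm:lower}
Fix $1\le q\le p\le\infty$.  Let $k=2$ if $q=1$, and otherwise let $k$ be the
least even integer with $k\ge q^*$.  For every $T\ge1$ there are dimensions
$m,n\le(2T+2)^{k+1}$ and a vector $b$ with the following property.  For
$X=B_p$, $Y=B_q$, $c=0$, and every deterministic method making at most $T$
queries, there is a matrix with $\norm A_{p,q}\le1$ on which the output
satisfies
\[
 \Gap(\widehat x,\widehat y)\ge\frac1{8k(T+1)^\gamma}.
\]
\end{theorem}

\paragraph{Proof roadmap.}
We represent each player by $M=T+1$ coefficients with respect to an orthogonal
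system, and bound these coefficients uniformly over the hidden multipliers.  We
then choose the multipliers so that each query advances by only one link of the
chain.

\begin{proof}
\emph{Two orthogonal systems.}
Consider a player with exponent $r$.  Its vectors are functions on
$\Omega\times\{1,\ldots,2M\}$ for a finite set $\Omega$.  In this proof, inner
products and $L_r$ norms refer to the uniform probability measure, so an $L_r$
ball is a known multiple of $B_r$.  Choose orthogonal functions
$u_1,\ldots,u_M$ on $\Omega$ and a radius $R$ in one of two ways.
\begin{itemize}[leftmargin=2em]
\item \emph{Blocks}: $\Omega=\{1,\ldots,M\}$, $u_l$ is the indicator of $l$,
and $R=1$.
\item \emph{Signs}, used only for $r<2$: the $u_l$ are $k$-wise independent
uniform signs, and $R=\sqrt M$.  We can take $|\Omega|\le(2M)^k$: evaluate a
uniformly random polynomial of degree less than $k$ at $M$ points of a field of
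order $2^j\in[M,2M)$, and apply a nontrivial additive character.
\end{itemize}
For multipliers $s_l\in[-1,1]^{2M}$ of mean square $1/2$, put
$U_l=u_l\otimes s_l$ and $\xi_l(x)=\ip{U_l}x/\ip{U_l}{U_l}$.  The $U_l$ are
orthogonal, and in both systems $\norm{\sum_lU_l}_{L_r}\le R$.

Let $\norm x_{L_r}\le R$.  For blocks, $|\xi_l(x)|$ is at most twice the mean
of $|x|$ on the $l$th block.  Hence
\begin{equation}\label{eq:blocks}
 \norm{\xi(x)}_r\le2M^{1/r},\qquad\text{and so}\qquad
 \norm{\xi(x)}_2\le2\sqrt M\quad\text{if }r\ge2.
\end{equation}
For signs, $\xi_l(x)=2\ip{U_l}x$.  Khintchine's inequality for the even moment
$k$ needs only $k$-wise independence and gives
$\norm{\sum_l\alpha_lU_l}_{L_k}\le\sqrt k\norm\alpha_2$.  By H\"older's
inequality,
\begin{equation}\label{eq:signs}
 \norm{\xi(x)}_\infty\le2\sqrt M,\qquad
 \norm{\xi(x)}_2\le2\sqrt{kM}\quad\text{if }r^*\le k.
\end{equation}

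\emph{The game and its norm.}
Write $U_l,\xi_l$ for the $x$-player and $V_l,\eta_l$ for the $y$-player.  With
$\xi_0=0$, let
\[
 f(x,y)=\beta(x,y)-\eta_1(y),\qquad
 \beta(x,y)=\sum_{l=1}^M\eta_l(y)\bigl(\xi_l(x)-\xi_{l-1}(x)\bigr).
\]
If $q>1$, use blocks for a player with exponent at least two and signs
otherwise.  On the two balls, \eqref{eq:blocks} and \eqref{eq:signs} give
$|\beta|\le2\norm\eta_2\norm\xi_2\le8kM$.  If $q=1$, use blocks for $y$; for
$x$, use blocks if $p\ge2$ and signs if $p<2$.  Then
$|\beta|\le2\norm\eta_1\norm\xi_\infty\le8M^{1+1/\hp}$.  In all cases
$|\beta|\le8kM^\gamma$, whatever the multipliers are.

\emph{The resisting oracle.}
Any $M$ homogeneous linear equations have an admissible multiplier as a
solution.  Indeed, an extreme point of the solution set within $[-1,1]^{2M}$
has at least $M$ coordinates equal to $\pm1$, and can be scaled down to mean
square $1/2$.

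Fix $V_1$ in advance; this fixes the linear term of $f$.  We may assume that
exactly $T$ queries are made, and we treat the output as query number $M$.
After receiving the query $(x_t,y_t)$, choose $U_t$ orthogonal to
$x_1,\ldots,x_t$ and, if $t<M$, choose $V_{t+1}$ orthogonal to
$y_1,\ldots,y_t$.  In the completed instance, $\xi_l(x_t)=0$ for $l\ge t$ and
$\eta_l(y_t)=0$ for $l>t$.  The functionals $\beta(x_t,\cdot)$ and
$\beta(\cdot,y_t)$ therefore involve only $U_1,\ldots,U_t$ and
$V_1,\ldots,V_t$.  So the $t$th answer can be given at time $t$, and it is
correct for the completed instance.

\emph{The gap.}
The feasible point $x^\circ=\sum_lU_l$ has $f(x^\circ,\cdot)=0$.  The feasible
point $y^\circ=-\sum_lV_l$ has
$f(\widehat x,y^\circ)=1-\xi_M(\widehat x)=1$.  The gap is thus at least one.
Rescaling the balls to $B_p,B_q$ and dividing $f$ by $8kM^\gamma$ proves the
theorem.
\end{proof}

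For $q=1$, replacing $(A,b)$ by the stack of $(A,b)$ and $(-A,-b)$ gives the
same bound with $Y$ a simplex of twice the dimension.

\subsection{The matching upper bound}

\begin{theorem}[Bilinear games in $\ell_p$--$\ell_q$ geometry]\label{thm:main}
Let $1\le q\le p\le\infty$.  There is a deterministic method with inputs
$p,q,X,Y,b,c,\eps$ that returns a point of $X\times Y$ with gap at most $\eps$
after at most
\[
 \Kbar^{1/\gamma}\bigl(\log_2(4mn\Kbar)\bigr)^C
\]
queries, where $\Kbar:=\max\{1,\norm A_{p,q}/\eps\}$ and $C$ is an absolute
constant.
\end{theorem}

By Theorem~\ref{thm:lower}, the exponent $1/\gamma$ is optimal for every fixed
pair $(p,q)$.  As a special case, for all $1\le p,s\le\infty$ the regression
problem $\min_{\norm x_p\le R}\norm{Ax-b}_s$ can be solved to additive error
$\eps$ with $\widetilde O(1+R\norm A_{p\to s}/\eps)$ products.

\paragraph{Scope.}
Optimality refers to deterministic methods, to dimensions at least those in
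Theorem~\ref{thm:lower}, and to the polynomial exponent.  We do not prove
randomized lower bounds, optimize logarithms, or analyze bit complexity.  The
solver of Section~\ref{sec:general}, which is optimal whenever $\gamma=1$,
performs in each step two separable convex minimizations over $Z$ and
$\widetilde O(m+n)$ further operations.  The solver of Section~\ref{sec:one}
stores an $m\times n$ model and solves explicit convex and convex--concave
problems involving it, so its gain is in the number of queries only.

\subsection{Proof structure of the main theorem}

Both solvers rest on one inequality, \eqref{eq:energy} below, of the form
\[
 \text{weighted gap}\ \le\
 \text{comparator cost}-\text{dissipation}+\text{cross terms}.
\]
Table~\ref{tab:modules} shows where its terms are controlled.

\begin{table}[ht]
\centering
\small
\caption{Components of the proof of Theorem~\ref{thm:main}.}
\label{tab:modules}
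\begin{tabular}{@{}lll@{}}
\toprule
Section & Construction & Consequence\\
\midrule
\ref{sec:below} & Dyadic centers & Envelope and square function bounded for $r\le2$\\
\ref{sec:above} & Movement-based diagonal weights & Square function bounded for $r>2$\\
\ref{sec:general} & Grothendieck's inequality & Rate $T^{-1}$ for all $p,q$\\
\ref{sec:one} & Tested trials with a matrix model & Rate $T^{-1-1/\hp}$ for $q=1$\\
\ref{sec:global} & Doubling of the norm guess & No knowledge of $\norm A_{p,q}$\\
\bottomrule
\end{tabular}
\end{table}

\section{Power geometry and the energy inequality}
\label{sec:energy}

Fix a horizon $T\ge2$ and put
\[
 \Lambda:=2+\lceil\log_2\max\{m,n,T\}\rceil\ge3.
\]
In Sections~\ref{sec:energy}--\ref{sec:one} we assume
\begin{equation}\label{eq:normalized}
 p,q\in[1+1/\Lambda,\,1+\Lambda],\qquad \norm A_{p,q}\le1.
\end{equation}
Section~\ref{sec:global} reduces the general case to this one.  The interval in
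\eqref{eq:normalized} is closed under conjugation, and $r$ always denotes an
exponent in it.

\subsection{The power mirror map}

For a differentiable convex function $\rho$, write
$D_\rho(u,w)=\rho(u)-\rho(w)-\ip{\grad\rho(w)}{u-w}$.  Let
\[
 h(u)=\frac1r\norm u_r^r,\qquad h^*(\theta)=\frac1{r^*}\norm\theta_{r^*}^{r^*},
 \qquad D:=D_h.
\]
The divergence $D$ is a sum over coordinates, and we use the same symbol for
scalars.  For points of $\R^n\times\R^m$, $D$ is the sum of the divergences
with $r=p$ and $r=q$.  The map $\grad h$ is a bijection from $B_r$ onto
$B_{r^*}$, and
\begin{equation}\label{eq:fenchel}
 D(u,w)=h(u)+h^*(\grad h(w))-\ip{\grad h(w)}u\le2\qquad(u,w\in B_r).
\end{equation}

\begin{lemma}[Lower bounds on the divergence]\label{lem:power}
If $r\ge2$, then
\begin{equation}\label{eq:uniform}
 D(u,w)\ge\frac4r\norm{\frac{u-w}2}_r^r,\qquad\text{and hence}\qquad
 \norm{u-w}_r\le3D(u,w)^{1/r}.
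\end{equation}
If $r\le2$, let $u,w\in\R$, let $\mu=\max\{|u|,|w|\}$, and let $d$ be either
$D(u,w)$ or $D(w,u)$.  Then
\begin{align}
 (u-w)^2&\le2\Lambda d\,\mu^{2-r},\label{eq:local}\\
 \bigl(|u|^{r/2}-|w|^{r/2}\bigr)^2&\le2\Lambda d,\label{eq:mazur}\\
 \mu^r&\le2|w|^r+4\Lambda d.\label{eq:growth}
\end{align}
\end{lemma}

\begin{proof}
In one variable, $h'$ is absolutely continuous and $h''(s)=(r-1)|s|^{r-2}$.
For $r\ge2$, the integral of $h''$ over an interval of length $\delta$ is
smallest when the interval is centered at zero, where it equals
$2^{2-r}\delta^{r-1}$.  A second integration gives the first part of
\eqref{eq:uniform}, and $(r/4)^{1/r}\le3/2$ gives the second.

For $r\le2$ and $\mu>0$, we have $h''\ge\mu^{r-2}/\Lambda$ between $u$ and $w$,
which gives \eqref{eq:local}.  For $0\le s\le\mu$ we have
$\mu^{r/2}-s^{r/2}\le\mu^{r/2-1}(\mu-s)$, so \eqref{eq:local} implies
\eqref{eq:mazur}.  Finally, \eqref{eq:growth} follows from \eqref{eq:mazur} and
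$(s+s')^2\le2s^2+2s'^2$.
\end{proof}

\subsection{Extragradient steps with a prediction}

Write points of $Z$ as $w=(w^x,w^y)$ and let
\[
 F(w):=(A^\top w^y+c,\ b-Aw^x).
\]
One query evaluates $F$, and $\ip{F(w)}{w-u}=f(w^x,u^y)-f(u^x,w^y)$.  This
quantity is nonnegative when $u$ is a saddle point and $w\in Z$.  It is also
affine in $w$.  Hence, for weights $a_s\ge0$ with positive sum, the weighted
average $\widehat w$ of points $w_s\in Z$ satisfies
\begin{equation}\label{eq:gapaverage}
 \Gap(\widehat w)=\max_{u\in Z}\frac{\sum_sa_s\ip{F(w_s)}{w_s-u}}{\sum_sa_s}.
\end{equation}

Put $z_0=0$, which need not belong to $Z$.  Step $t$ uses a weight $a_t\ge0$, a
nonnegative strictly convex $C^1$ regularizer
$\rho_t(u)=\rho_t^x(u^x)+\rho_t^y(u^y)$, and a prediction $g_t$ of $F(w_t)$.
It consists of the two points
\begin{equation}\label{eq:step}
 w_t=\argmin_{u\in Z}\{a_t\ip{g_t}u+\rho_t(u)\},\qquad
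 z_t=\argmin_{u\in Z}\{a_t\ip{F(w_t)}u+\rho_t(u)\}.
\end{equation}
Define the comparator cost, the dissipation, and the square function by
\begin{align*}
 \Gamma_t(u)&:=\sum_{s\le t}\bigl[\rho_s(u)-D_{\rho_s}(u,z_s)\bigr],\\
 N_t&:=\sum_{s\le t}\bigl[\rho_s(w_s)+D_{\rho_s}(z_s,w_s)\bigr],\\
 S_t&:=\Bigl(\sum_{s\le t}\bigl[(w_s-z_{s-1})^2+(z_s-w_s)^2\bigr]\Bigr)^{1/2}.
\end{align*}
Note that $S_t$ is a vector.  The next lemma is the standard extragradient
calculation \citep{Nemirovski2004,RakhlinSridharan2013}, written for varying
regularizers.

\begin{lemma}[Energy inequality]\label{lem:energy}
For every $u\in Z$,
\begin{equation}\label{eq:energy}
 \sum_{s\le t}a_s\ip{F(w_s)}{w_s-u}
 \le\Gamma_t(u)-N_t+\sum_{s\le t}a_s\ip{F(w_s)-g_s}{w_s-z_s}.
\end{equation}
\end{lemma}

\begin{proof}
Drop the index $s$.  The optimality conditions in \eqref{eq:step} give
\begin{align*}
 a\ip{F(w)}{z-u}&\le\ip{\grad\rho(z)}{u-z}=\rho(u)-\rho(z)-D_\rho(u,z),\\
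 a\ip g{w-z}&\le\ip{\grad\rho(w)}{z-w}=\rho(z)-\rho(w)-D_\rho(z,w).
\end{align*}
Add these two inequalities, add $a\ip{F(w)-g}{w-z}$ to both sides, and sum over
$s$.
\end{proof}

The next two sections concern a single player with exponent $r$.  There
$w_1,z_1,w_2,z_2,\ldots$ are arbitrary points of $B_r$, and $\Gamma_t,N_t,S_t$
denote that player's parts of the quantities above.

\section[The dyadic regularizer and the case r<=2]{The dyadic regularizer and the case $r\le2$}
\label{sec:below}

Ordinary mirror prox controls consecutive displacements in a local norm.  It
does not prevent the iterates from drifting slowly through many disjoint
supports.  To exclude this we use several centers on a dyadic schedule, an idea
taken from \citep{KOS2026}.

For each level $l=0,\ldots,\lfloor\log_2T\rfloor$, divide the positive integers
into consecutive blocks of length $2^l$.  There are at most $\Lambda$ levels.
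The first block $I$ of each level has center $\zeta_I=0$.  If $I^+$ is the
block following $I$ on the same level, its center is defined by
\[
 \grad h(\zeta_{I^+})=\frac1{|I|}\sum_{s\in I}\grad h(z_s).
\]
All centers lie in $B_r$.  The \emph{dyadic regularizer} is
\begin{equation}\label{eq:dyadic}
 \rho_t(u):=\sum_{I\ni t}\frac1{|I|}D(u,\zeta_I).
\end{equation}
It depends only on $z_1,\ldots,z_{t-1}$.  The block $\{t\}$ has center
$z_{t-1}$, and the coefficients sum to at most two.  Together with
\eqref{eq:fenchel}, this gives
\begin{equation}\label{eq:dyadicbasic}
 \rho_t(u)\ge D(u,z_{t-1}),\qquad D\le D_{\rho_t}\le2D,\qquad N_t\le N_{t-1}+8.
\end{equation}

\begin{lemma}[Comparator cost]\label{lem:dyadiccost}
For every exponent $r$, every $t\le T$, and every $u\in B_r$, the dyadic
regularizer satisfies $\Gamma_t(u)\le\Lambda$.
\end{lemma}

\begin{proof}
By \eqref{eq:fenchel}, $D(u,z)$ is a convex function of $\grad h(z)$.  A block
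$I\subseteq[1,t]$ therefore contributes
\[
 D(u,\zeta_I)-\frac1{|I|}\sum_{s\in I}D(u,z_s)\le D(u,\zeta_I)-D(u,\zeta_{I^+})
\]
to $\Gamma_t(u)$.  An unfinished block $I$ contributes at most $D(u,\zeta_I)$.
Each level thus telescopes to at most $D(u,0)=h(u)\le1$.
\end{proof}

\begin{proposition}[Envelope and square function]\label{prop:envelope}
Let $r\le2$ and $t\le T$, and let
$\bar z:=\max_{s\le t}\max\{|w_s|,|z_s|\}$ be the coordinatewise envelope of
the trajectory.  With the dyadic regularizer,
\begin{equation}\label{eq:envelope}
 \norm{\bar z}_r^r\le4\Lambda^2(1+N_t),\qquad
 \norm{S_t}_r^2\le8\Lambda^3N_t(1+N_t).
\end{equation}
\end{proposition}

The proof is the chaining argument of the Rademacher--Menshov inequality,
applied to $|w_s|^{r/2}$ one coordinate at a time.  The dissipation pays for
the variance of this sequence on every dyadic block.

\begin{proof}
\emph{The envelope.}
Fix a coordinate $i$ and put $\phi_s=|w_{s,i}|^{r/2}$.  For a block
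$I\subseteq[1,t]$, let $\mu_{I,i}$ and $\Var_{I,i}$ be the mean and variance of
$\phi_s$ over $s\in I$.  A variance is at most the mean square distance to any
constant, so \eqref{eq:mazur} gives
\[
 \Var_{I,i}\le\frac{2\Lambda}{|I|}\sum_{s\in I}D(w_{s,i},\zeta_{I,i}),
 \qquad\text{and hence}\qquad
 \sum_i\sum_{I\subseteq[1,t]}\Var_{I,i}\le2\Lambda\sum_{s\le t}\rho_s(w_s).
\]
If $I'$ is one half of $I$, then $(\mu_{I',i}-\mu_{I,i})^2\le\Var_{I,i}$.

The binary expansion of $t$ partitions $[1,t]$ into a family $\mathcal J$ of at
most $\Lambda$ blocks.  Descending from the member of $\mathcal J$ that
contains $s$ to the block $\{s\}$ writes $\phi_s$ as one mean plus at most
$\Lambda-1$ differences of means.  By Cauchy--Schwarz,
\[
 \max_{s\le t}\phi_s^2\le\Lambda\Bigl(\sum_{I\in\mathcal J}\mu_{I,i}^2
 +\sum_{I\subseteq[1,t]}\Var_{I,i}\Bigr).
\]
For each $I$ we have
$\sum_i\mu_{I,i}^2\le|I|^{-1}\sum_{s\in I}\norm{w_s}_r^r\le1$.  Summing over
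$i$ therefore gives
\[
 \sum_i\max_{s\le t}|w_{s,i}|^r\le\Lambda^2+2\Lambda^2\sum_{s\le t}\rho_s(w_s).
\]
By \eqref{eq:growth}, $\norm{\bar z}_r^r$ is at most twice the left side plus
$4\Lambda\sum_{s\le t}D(z_s,w_s)$.  This proves the first bound.

\emph{The square function.}
Put $n_i=\sum_{s\le t}[D(w_{s,i},z_{s-1,i})+D(z_{s,i},w_{s,i})]$.  By
\eqref{eq:dyadicbasic}, $\sum_in_i\le N_t$.  By \eqref{eq:local},
$S_{t,i}^2\le2\Lambda n_i\bar z_i^{\,2-r}$.  H\"older's inequality with
exponents $2/r$ and $2/(2-r)$ gives
$\norm{S_t}_r^2\le2\Lambda N_t\norm{\bar z}_r^{2-r}$.  Since $(2-r)/r\le1$, the
second bound follows from the first.
\end{proof}

\section[The adaptive regularizer for r>2]{The adaptive regularizer for $r>2$}
\label{sec:above}

Above two, the power map pays for one large move in a coordinate but not for
many small ones.  We add a diagonal quadratic that grows on the coordinates
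where small moves have accumulated.  Put $\alpha=r/2$, $\kappa=64r$, and
$S_{-1}=S_0=0$.  For $t\ge0$ let $v_t=(S_{t-1}^2/\kappa)^{\alpha-1}$, and define
\begin{equation}\label{eq:adaptive}
 \rho_t(u):=D(u,z_{t-1})+\frac12\ip{v_{t-1}}{(u-z_{t-1})^2}
 +\frac12\ip{v_t-v_{t-1}}{u^2}.
\end{equation}
The weights $v_t$ are nondecreasing, $\rho_t$ is known before step $t$, and
$D_{\rho_t}(u,z)=D(u,z)+\frac12\ip{v_t}{(u-z)^2}$.

\begin{proposition}[Square function above two]\label{prop:above}
With the regularizer \eqref{eq:adaptive}, for all $t$ and $u\in B_r$,
\[
 \Gamma_t(u)\le1+\frac{N_t}2,\qquad \norm{S_t}_r^2\le64r(1+N_t).
\]
\end{proposition}

Both claims follow from the single estimate
\begin{equation}\label{eq:abovekey}
 \norm{S_t^2/\kappa}_\alpha^\alpha\le N_t.
\end{equation}
To prove it, we charge the largest increment of each coordinate to the power
map and the rest to the diagonal weights.

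\begin{proof}
Let $\delta_s=S_s^2-S_{s-1}^2$ and $M=\max_{s\le t}\delta_s$, coordinatewise.
By the definition of $N_t$,
\begin{equation}\label{eq:abovedissipation}
 N_t\ge\sum_{s\le t}\bigl[D(w_s,z_{s-1})+D(z_s,w_s)\bigr]
 +\frac12\sum_{s\le t}\ip{v_{s-1}}{\delta_s}.
\end{equation}

\emph{Accumulated small moves.}
Fix a coordinate.  If $\sigma\in[S_{s-1}^2,S_s^2]$, then
$S_{s-2}^2\ge\sigma-2M$.  Hence
\[
 \sum_{s\le t}(S_{s-2}^2)^{\alpha-1}\delta_s
 \ge\int_0^{S_t^2}(\sigma-2M)_+^{\alpha-1}\,d\sigma
 =\frac1\alpha(S_t^2-2M)_+^\alpha.
\]
Summing over coordinates and using \eqref{eq:abovedissipation} gives
\begin{equation}\label{eq:smallmoves}
 \norm{(S_t^2-2M)_+/\kappa}_\alpha^\alpha
 \le\frac\alpha\kappa\sum_{s\le t}\ip{v_{s-1}}{\delta_s}\le\frac{N_t}{64}.
\end{equation}

\emph{The largest move.}
Each $\delta_s$ is at most twice the larger of its two squared displacements.
Thus \eqref{eq:uniform} and \eqref{eq:abovedissipation} give
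$\norm M_\alpha^\alpha\le8^\alpha rN_t/4$.  Since $(16r)^{2/r}\le32$ for
$r\ge2$,
\begin{equation}\label{eq:largemove}
 \norm{2M/\kappa}_\alpha
 \le\frac{(16r)^{1/\alpha}}{4r}\Bigl(\frac{N_t}{64}\Bigr)^{1/\alpha}
 \le\frac8r\Bigl(\frac{N_t}{64}\Bigr)^{1/\alpha}.
\end{equation}
By \eqref{eq:smallmoves}, \eqref{eq:largemove}, and the triangle inequality,
the left side of \eqref{eq:abovekey} is at most
$(1+8/r)^{r/2}N_t/64\le e^4N_t/64\le N_t$.

\emph{The two claims.}
First, $\norm{S_t}_r^2=\norm{S_t^2}_\alpha\le\kappa N_t^{1/\alpha}\le\kappa(1+N_t)$.
Second, the sum defining $\Gamma_t$ telescopes, and $v_0=0$, so
$\Gamma_t(u)\le h(u)+\frac12\ip{v_t}{u^2}$.  We have $h(u)\le1/2$ and
$\norm{u^2}_\alpha\le1$.  H\"older's inequality and \eqref{eq:abovekey} give
$\ip{v_t}{u^2}\le N_t^{1-1/\alpha}\le1+N_t$, which completes the proof.
\end{proof}

\section[The solver for general p and q]{The solver for general $p$ and $q$}
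\label{sec:general}

We use Grothendieck's inequality in the following form
\citep{Pisier2012}.  For every real matrix $(G_{ij})$ and all vectors
$\theta_i,\theta'_j$ in the unit ball of a Hilbert space,
\[
 \Bigl|\sum_{i,j}G_{ij}\ip{\theta_i}{\theta'_j}\Bigr|
 \le2\max_{|s_i|,|s'_j|\le1}\Bigl|\sum_{i,j}G_{ij}s_is'_j\Bigr|.
\]

\begin{lemma}[Krivine's square-function inequality \citep{Krivine1974}]
\label{lem:krivine}
For finite families $x_k\in\R^n$ and $y_k\in\R^m$,
\[
 \Bigl|\sum_k\ip{y_k}{Ax_k}\Bigr|
 \le2\norm A_{p,q}\Bigl\|\Bigl(\sum_kx_k^2\Bigr)^{1/2}\Bigr\|_p
 \Bigl\|\Bigl(\sum_ky_k^2\Bigr)^{1/2}\Bigr\|_q.
\]
\end{lemma}

\begin{proof}
Let $S^x,S^y$ be the two square functions on the right.  Apply Grothendieck's
inequality to $G_{ij}=S^y_iA_{ij}S^x_j$, $\theta_i=(y_{k,i}/S^y_i)_k$, and
$\theta'_j=(x_{k,j}/S^x_j)_k$, omitting coordinates where the denominator
vanishes.  Multiplying coordinates by numbers in $[-1,1]$ does not increase an
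$\ell_r$ norm.
\end{proof}

The solver gives each player the dyadic regularizer \eqref{eq:dyadic} if its
exponent is at most two, and the adaptive regularizer \eqref{eq:adaptive}
otherwise.  It performs the step \eqref{eq:step} for $t=1,\ldots,T$ with
\begin{equation}\label{eq:generalparameters}
 g_t=F(z_{t-1}),\qquad a_t=a:=\frac1{960\Lambda^4},
\end{equation}
and returns the average $\widehat w$ of $w_1,\ldots,w_T$.

\begin{proposition}[The general solver]\label{prop:general}
Under \eqref{eq:normalized}, this solver makes at most $2T$ queries, and
\[
 \Gap(\widehat w)\le\frac{2880\Lambda^5}T.
\]
\end{proposition}

An individual cross term may exceed the dissipation of its step, so we bound
only their sum.  The square-function bound in \eqref{eq:envelope} is quadratic
in the dissipation, and a short induction keeps it in the range where it can be
absorbed.

\begin{proof}
We have
\[
 \ip{F(w_s)-g_s}{w_s-z_s}
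 =\ip{w_s^y-z_{s-1}^y}{A(w_s^x-z_s^x)}-\ip{w_s^y-z_s^y}{A(w_s^x-z_{s-1}^x)}.
\]
Lemma~\ref{lem:krivine}, applied to these $2t$ pairs, gives
\begin{equation}\label{eq:crosssum}
 \sum_{s\le t}\ip{F(w_s)-g_s}{w_s-z_s}\le2\norm{S_t^x}_p\norm{S_t^y}_q.
\end{equation}

Let $N_t=N_t^x+N_t^y$ be the total dissipation.  We show by induction that
$N_t\le12\Lambda$, starting from $N_0=0$.  Suppose $N_{t-1}\le12\Lambda$.  By
\eqref{eq:dyadicbasic}, a player with the dyadic regularizer has dissipation at
most $12\Lambda+8\le15\Lambda$ at time $t$.
Propositions~\ref{prop:envelope} and~\ref{prop:above} then show that both
$\norm{S_t^x}_p^2$ and $\norm{S_t^y}_q^2$ are at most $120\Lambda^4(1+N_t)$.
Lemma~\ref{lem:dyadiccost} and Proposition~\ref{prop:above} give
$\Gamma_t(u)\le2\Lambda+N_t/2$.  Substituting these bounds and
\eqref{eq:crosssum} into \eqref{eq:energy} yields, for all $u\in Z$,
\begin{equation}\label{eq:generalenergy}
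 a\sum_{s\le t}\ip{F(w_s)}{w_s-u}
 \le2\Lambda-\frac{N_t}2+\frac{1+N_t}4\le3\Lambda-\frac{N_t}4.
\end{equation}
At a saddle point $u$ the left side is nonnegative, so $N_t\le12\Lambda$.  This
closes the induction.  Finally, \eqref{eq:generalenergy} at $t=T$ and
\eqref{eq:gapaverage} give $\Gap(\widehat w)\le3\Lambda/(aT)$.
\end{proof}

\section[The solver for q=1]{The solver for $q=1$}
\label{sec:one}

In the normalization \eqref{eq:normalized}, the case $q=1$ becomes
$q=1+1/\Lambda$, which we assume in this section.  The only property of $A$
that we use is that each row satisfies $\norm{A_i}_{p^*}\le1$.  Both players
use the dyadic regularizer.  Put
\[
 \tau:=\frac{20\Lambda}T,
\]
and let $\bar a>0$ be a target weight, to be fixed in \eqref{eq:abar}.  We
write $U\lesssim V$ if $U\le\Lambda^CV$ for an absolute constant $C$.  These
constants do not depend on $p$ or on $\bar a$.

\subsection{The matrix model}

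The solver runs trials $k=1,\ldots,T$.  Some of them are accepted, and these
become the steps $t=1,2,\ldots$ of Section~\ref{sec:energy}.  At the start of
trial $k$, let $\bar x$ and $\bar y$ be the coordinatewise envelopes of all
accepted points $w_s,z_s$, together with $z_0=0$.  Define row weights and a
row potential by
\[
 \omega_i:=\bar y_i^{\,q}+\frac1m,\qquad
 \psi(v):=\begin{cases}
 \norm v_{p^*}^2,&p\ge2,\\[1mm]
 \sum_j\bar x_j^{\,2-p}v_j^2+\norm v_{p^*}^{p^*},&p<2.
 \end{cases}
\]
Let $\mathcal A_k$ be the set of matrices whose rows lie in $B_{p^*}$ and which
agree with all answers received in trials $1,\ldots,k-1$.  It is compact and
convex, and it contains $A$.  The model is
\begin{equation}\label{eq:model}
 \widehat A_k:=\argmin_{G\in\mathcal A_k}\Psi_k(G),\qquad
 \Psi_k(G):=\sum_{i=1}^m\omega_i\psi(G_i).
\end{equation}
For the analysis we define $\widehat A_{T+1}$ in the same way.

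\subsection{The observable trial}

Suppose that $t-1$ trials have been accepted before trial $k$.  Query $z_{t-1}$
and form the affine prediction
\[
 \widehat F(w):=F(z_{t-1})+
 \bigl(\widehat A_k^\top(w^y-z_{t-1}^y),\ -\widehat A_k(w^x-z_{t-1}^x)\bigr).
\]
For $a\in[0,\bar a]$, let $w(a)\in Z$ solve
\begin{equation}\label{eq:modelvi}
 \ip{a\widehat F(w(a))+\grad\rho_t(w(a))}{u-w(a)}\ge0\qquad(u\in Z).
\end{equation}
The linear part of $\widehat F$ is skew-symmetric, so the operator in
\eqref{eq:modelvi} is continuous and strictly monotone.  The solution therefore
exists and is unique.  By compactness and uniqueness it is continuous in $a$.
Computing it requires no query.  Choose the weight as follows.
\begin{enumerate}[label=(\roman*)]
\item If $\rho_t(w(\bar a))\le\tau$, take $a=\bar a$.
\item Otherwise, if $\rho_t(w(0))\ge\tau$, take $a=0$.
\item Otherwise, take the least $a\in(0,\bar a)$ with $\rho_t(w(a))=\tau$.
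\end{enumerate}
Put $w=w(a)$, query $w$, and compute
$z=\argmin_{u\in Z}\{a\ip{F(w)}u+\rho_t(u)\}$.  Then test
\begin{equation}\label{eq:guard}
 \frac12D(z,w)-a\ip{F(w)-\widehat F(w)}{w-z}\ge-\frac1T.
\end{equation}
If the test fails, the outcome is $\Model$ and the pair $(w,z)$ is discarded.
If it passes, the trial is accepted as step $t$, with
$(a_t,g_t,w_t,z_t)=(a,\widehat F(w),w,z)$.  The outcome is then $\Full$ in
case~(i) and $\Short$ in cases (ii) and~(iii).  By \eqref{eq:modelvi}, accepted
trials satisfy \eqref{eq:step}.  After $T$ trials the solver returns the
$a_t$-weighted average $\widehat w$ of the accepted points $w_t$.

\subsection{Two bounded budgets}

Define the change of the model in trial $k$ by
$\Delta_k:=D_{\Psi_k}(\widehat A_{k+1},\widehat A_k)\ge0$.

\begin{lemma}[Dissipation and model budgets]\label{lem:budgets}
For every $\bar a>0$, the following statements hold.
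\begin{enumerate}[label=(\alph*)]
\item After any number $t$ of accepted trials,
$\sum_{s\le t}a_s\ip{F(w_s)}{w_s-u}\le3\Lambda$ for all $u\in Z$.
\item At most $T/4$ trials have outcome $\Short$.
\item In every trial $\sum_i\omega_i\le25\Lambda^3$, and
$\sum_{k=1}^T\Delta_k\le625\Lambda^6$.
\end{enumerate}
\end{lemma}

\begin{proof}
By \eqref{eq:guard}, the cross terms in \eqref{eq:energy} sum to at most
$N_t/2+t/T$.  With Lemma~\ref{lem:dyadiccost}, this gives
\[
 \sum_{s\le t}a_s\ip{F(w_s)}{w_s-u}\le2\Lambda+1-\frac{N_t}2,
\]
which proves (a).  Taking $u$ to be a saddle point gives $N_t\le5\Lambda$.
Each $\Short$ trial contributes $\rho_s(w_s)\ge\tau$ to the dissipation, so
there are at most $5\Lambda/\tau=T/4$ of them.

Proposition~\ref{prop:envelope} now gives $\norm{\bar y}_q^q\le24\Lambda^3$,
and also $\norm{\bar x}_p^p\le24\Lambda^3$ if $p<2$.  Hence
$\sum_i\omega_i\le25\Lambda^3$.  If $p\ge2$, then $\psi(A_i)\le1$.  If $p<2$,
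H\"older's inequality and the identity
\begin{equation}\label{eq:exponents}
 \frac{2-p}p+\frac2{p^*}=1
\end{equation}
give $\psi(A_i)\le\norm{\bar x}_p^{2-p}+1\le25\Lambda^3$.  In both cases
$\Psi_{T+1}(A)\le625\Lambda^6$.

The envelopes only grow, so $\Psi_{k+1}\ge\Psi_k$.  Moreover,
$\widehat A_{k+1}\in\mathcal A_{k+1}\subseteq\mathcal A_k$.  First-order
optimality in \eqref{eq:model} therefore gives
\[
 \Psi_{k+1}(\widehat A_{k+1})\ge\Psi_k(\widehat A_{k+1})
 \ge\Psi_k(\widehat A_k)+\Delta_k.
\]
Summing over $k$ and using $\Psi_{T+1}(\widehat A_{T+1})\le\Psi_{T+1}(A)$
proves (c).
\end{proof}

\subsection{The mixed residual}

Call trial $k$ \emph{quiet} if $\Delta_k\le2500\Lambda^6/T$.  By
Lemma~\ref{lem:budgets}(c), at most $T/4$ trials are not quiet.

\begin{lemma}[Cross term of a quiet trial]\label{lem:residual}
There is an absolute constant $C_1$ such that, for every $\bar a>0$, every
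quiet trial with $\rho_t(w)\le\tau$ satisfies
\begin{equation}\label{eq:residual}
 \bigl|\ip{F(w)-\widehat F(w)}{w-z}\bigr|
 \le\Lambda^{C_1}T^{-1/\hp}\Bigl(\frac1T+D(z,w)\Bigr).
\end{equation}
\end{lemma}

\paragraph{Proof roadmap.}
On the queried directions, the error of the model equals its next change.  We
assign to each row of this change a size $e_i$, bound its pairing with an
$x$-displacement in terms of $e_i$, and sum against a $y$-displacement.  The
trial points need not lie under the envelopes, and \eqref{eq:growth} accounts
for the excess.

\begin{proof}
Put $E=\widehat A_{k+1}-\widehat A_k$.  Its rows satisfy $\norm{E_i}_{p^*}\le2$.
Since $\widehat A_{k+1}$ agrees with $A$ on the queries $z_{t-1}$ and $w$,
\begin{equation}\label{eq:errorform}
 \ip{F(w)-\widehat F(w)}{w-z}
 =\ip{w^y-z_{t-1}^y}{E(w^x-z^x)}-\ip{w^y-z^y}{E(w^x-z_{t-1}^x)}.
\end{equation}
For the two points $u\in\{z_{t-1},z\}$, define $d(z_{t-1})=D(w,z_{t-1})$ and
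$d(z)=D(z,w)$.  Let $d_j^x(u)$ and $d_i^y(u)$ be the coordinate terms of
$d(u)$.  By \eqref{eq:dyadicbasic},
\begin{equation}\label{eq:smallmove}
 d(z_{t-1})\le\tau\lesssim\frac1T.
\end{equation}
Let $\lambda_i$ be the $\psi$-divergence of the $i$th row of $\widehat A_{k+1}$
from that of $\widehat A_k$.  Then
$\sum_i\omega_i\lambda_i=\Delta_k\lesssim1/T$.

We first construct numbers $e_i\ge0$ such that, for both points $u$,
\begin{equation}\label{eq:rowsizes}
 e_i\lesssim1,\qquad e_i^2\lesssim\lambda_i+\frac1T,\qquad
 |\ip{E_i}{u^x-w^x}|\lesssim e_i\,T^{-1/\hp}\bigl(1+Td(u)\bigr).
\end{equation}

\emph{Row sizes for $p\ge2$.}
Take $e_i=\norm{E_i}_{p^*}\le2$.  For $1<s\le2$, the Bregman divergence of
$\norm\cdot_s^2$ is at least $(s-1)$ times the squared $\ell_s$ distance
\citep{BallCarlenLieb1994}.  Thus $e_i^2\le\Lambda\lambda_i$.  By
\eqref{eq:uniform},
\[
 \norm{u^x-w^x}_p\le3d(u)^{1/p}=3T^{-1/p}(Td(u))^{1/p}
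 \le3T^{-1/p}\bigl(1+Td(u)\bigr),
\]
and H\"older's inequality completes \eqref{eq:rowsizes}.

\emph{Row sizes for $p<2$.}
Put $\theta=(2-p)/p\in(0,1)$ and take
\[
 e_i^2=\sum_j|w_j^x|^{2-p}E_{ij}^2+T^{-\theta}\norm{E_i}_{p^*}^2.
\]
H\"older's inequality with \eqref{eq:exponents} gives $e_i^2\le8$.  Since
$|z_{t-1}^x|\le\bar x$, inequality \eqref{eq:growth} and the subadditivity of
$s\mapsto s^\theta$ give
$|w_j^x|^{2-p}\lesssim\bar x_j^{\,2-p}+d_j^x(z_{t-1})^\theta$.  Applying
H\"older's inequality again, then \eqref{eq:smallmove}, and then Young's
inequality, we obtain
\[
 e_i^2\lesssim\sum_j\bar x_j^{\,2-p}E_{ij}^2+T^{-\theta}\norm{E_i/2}_{p^*}^2
 \le\sum_j\bar x_j^{\,2-p}E_{ij}^2+\norm{E_i/2}_{p^*}^{p^*}+\frac1T
 \le\lambda_i+\frac1T.
\]
The last step is \eqref{eq:uniform} with $r=p^*$.

Next, \eqref{eq:local} and \eqref{eq:growth} give
\[
 |u_j^x-w_j^x|\lesssim|w_j^x|^{1-p/2}d_j^x(u)^{1/2}+d_j^x(u)^{1/p}.
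\]
Use Cauchy--Schwarz for the first term and H\"older's inequality for the
second.  Since $\norm{E_i}_{p^*}\le T^{1/p-1/2}e_i$, this gives
\[
 |\ip{E_i}{u^x-w^x}|
 \lesssim e_iT^{-1/2}\bigl[(Td(u))^{1/2}+(Td(u))^{1/p}\bigr]
 \le2e_iT^{-1/2}\bigl(1+Td(u)\bigr).
\]
This proves \eqref{eq:rowsizes} for $p<2$.

\emph{Summation over rows.}
Put $\widehat\omega_i=|w_i^y|^q+1/m$.  Since $|z_{t-1}^y|\le\bar y$, inequality
\eqref{eq:growth} gives
$\widehat\omega_i\le2\omega_i+4\Lambda d_i^y(z_{t-1})$.  By
\eqref{eq:rowsizes}, \eqref{eq:smallmove}, and Lemma~\ref{lem:budgets}(c),
\begin{equation}\label{eq:weightedrows}
 \sum_i\widehat\omega_ie_i^2
 \lesssim\sum_i\omega_i\Bigl(\lambda_i+\frac1T\Bigr)+d(z_{t-1})\lesssim\frac1T.
\end{equation}
We now use $q=1+1/\Lambda$ and $m^{1/\Lambda}\le2$.  For $\mu\ge1/m$ we have
$\mu^{2-q}\le4\mu^q$, and for $0\le\mu<1/m$ we have $\mu^{2-q}\le2/m$.  Hence
\eqref{eq:local} and \eqref{eq:growth} give
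\[
 |u_i^y-w_i^y|\lesssim\bigl(\widehat\omega_i\,d_i^y(u)\bigr)^{1/2}+d_i^y(u).
\]
By Cauchy--Schwarz, \eqref{eq:weightedrows}, and $e_i\lesssim1$,
\begin{equation}\label{eq:rowsum}
 \sum_i|u_i^y-w_i^y|\,e_i\lesssim\sqrt{d(u)/T}+d(u)
 \lesssim\frac1T\bigl(1+Td(u)\bigr).
\end{equation}
Each term of \eqref{eq:errorform} contains $z_{t-1}$ on one side of $E$ and $z$
on the other.  By \eqref{eq:rowsizes} and \eqref{eq:rowsum}, its absolute value
is
\[
 \lesssim T^{-1-1/\hp}\bigl(1+Td(z_{t-1})\bigr)\bigl(1+Td(z)\bigr).
\]
Now \eqref{eq:smallmove} gives \eqref{eq:residual}.
\end{proof}

\subsection{Weight balance}

Lemma~\ref{lem:residual} determines how large a weight the budget in
\eqref{eq:guard} can support.  Set
\begin{equation}\label{eq:abar}
 \bar a:=\frac{T^{1/\hp}}{2\Lambda^{C_1}}.
\end{equation}

\begin{proposition}[The $q=1$ solver]\label{prop:one}
Under \eqref{eq:normalized} with $q=1+1/\Lambda$, the solver makes at most $2T$
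queries, and
\[
 \Gap(\widehat w)\le\frac{12\Lambda^{C_1+1}}{T^{1+1/\hp}}.
\]
\end{proposition}

\begin{proof}
Every quiet trial is accepted.  In case (ii) we have $a=0$, so \eqref{eq:guard}
holds.  In cases (i) and (iii) we have $\rho_t(w)\le\tau$ and $a\le\bar a$, so
\eqref{eq:residual} and \eqref{eq:abar} imply \eqref{eq:guard}.

Consequently, at most $T/4$ trials have outcome $\Model$.  By
Lemma~\ref{lem:budgets}(b), at most $T/4$ have outcome $\Short$.  At least
$T/2$ trials therefore have outcome $\Full$, and the total weight is at least
$\bar aT/2$.  Lemma~\ref{lem:budgets}(a) and \eqref{eq:gapaverage} give
$\Gap(\widehat w)\le6\Lambda/(\bar aT)$.  Each trial queries only $z_{t-1}$ and
$w$.
\end{proof}

\section{Geometric summation and completion of the main theorem}
\label{sec:global}

Two assumptions remain to be removed: the restriction on the exponents in
\eqref{eq:normalized}, and the knowledge of $\norm A_{p,q}$.

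\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{Arbitrary exponents.}
Suppose first that $\norm A_{p,q}\le1$, and fix $T\ge2$.  Let $\tilde p$ and
$\tilde q$ be the points of $[1+1/\Lambda,1+\Lambda]$ nearest to $p$ and $q$.
Each reciprocal changes by at most $1/\Lambda$, so each norm changes by a
factor of at most two.  The game $f(2x,2y)/16$ on $(X/2)\times(Y/2)$ has matrix
$A/4$.  Its feasible sets lie in $B_{\tilde p}$ and $B_{\tilde q}$, and it
satisfies \eqref{eq:normalized} with these exponents.  Its gaps are those of
the original game divided by $16$.

If $\gamma=1$, apply Proposition~\ref{prop:general}.  Otherwise $q=1$, so
$\tilde q=1+1/\Lambda$, and $\max\{\tilde p,2\}\le\hp$; apply
Proposition~\ref{prop:one}.  In both cases $2T$ queries yield a point with
\begin{equation}\label{eq:rate}
 \Gap\le\Lambda^{C_2}T^{-\gamma}
\end{equation}
for an absolute constant $C_2$.

\emph{Unknown norm.}
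For $j=0,1,\ldots$, put
\[
 L_j=2^j\eps,\qquad \vartheta_j=\log_2(4mn2^j)\ge2,\qquad
 T_j=\bigl\lceil2^{j/\gamma}\vartheta_j^{C_3}\bigr\rceil.
\]
For this horizon, $\Lambda\le(C_3+3)\vartheta_j$.  A sufficiently large
absolute constant $C_3$ therefore makes the right side of \eqref{eq:rate} at
most $2^{-j}$.

Run the solver with horizon $T_j$ on $f/L_j$.  Abandon the run if some set
$\mathcal A_k$ is empty or if the total weight is zero.  Otherwise evaluate the
gap of the output for $f$, which takes one more query, and stop if it is at
most $\eps$.  Any returned point is thus correct.  If $L_j\ge\norm A_{p,q}$,
then the run succeeds by \eqref{eq:rate}.  The last index $J$ therefore
satisfies $2^J\le2\Kbar$.

\emph{Cost.}
Since $1\le\gamma\le3/2$, the numbers $2^{j/\gamma}$ grow geometrically with
ratio at least $2^{2/3}$.  The total number of queries is
\[
 \sum_{j=0}^J(2T_j+1)=O\bigl(2^{J/\gamma}\vartheta_J^{C_3}\bigr),
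\]
which gives the stated bound.
\end{proof}

\section{Conclusion}
\label{sec:conclusion}

Up to logarithmic factors, the optimal deterministic rate for
$\ell_p$--$\ell_q$ bilinear games with $q\le p$ is $T^{-1}$ when $q>1$ and
$T^{-1-1/\max\{p,2\}}$ when $q=1$.  In particular, products with $A$ and
$A^\top$ are enough to overcome the $\ell_\infty$ barrier.  Both upper bounds
tolerate steps with negative residual and control only the total, in one case
by Grothendieck's inequality and in the other by an observable budget.

Two questions are left open.  The lower bound uses determinism, and we do not
know whether randomization changes any of the exponents.  We also do not know
whether the rate $T^{-1-1/p}$ for $q=1$ and $2<p<\infty$ can be attained with
nearly linear work between queries.

\begin{thebibliography}{99}
\small

\bibitem{BachLevy2019}
F.~Bach and K.~Y. Levy.
A universal algorithm for variational inequalities adaptive to smoothness and noise.
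In \emph{COLT}, 2019.

\bibitem{BallCarlenLieb1994}
K.~Ball, E.~A. Carlen, and E.~H. Lieb.
Sharp uniform convexity and smoothness inequalities for trace norms.
\emph{Inventiones Mathematicae}, 115:463--482, 1994.

\bibitem{CohenSidfordTian2021}
M.~B. Cohen, A.~Sidford, and K.~Tian.
Relative Lipschitzness in extragradient methods and a direct recipe for acceleration.
In \emph{ITCS}, 2021.

\bibitem{DiakonikolasKornowski2026}
J.~Diakonikolas and G.~Kornowski.
Nearly-tight oracle complexity of packing and covering linear programs.
arXiv:2611.30805, 2026.

\bibitem{DuchiHazanSinger2011}
J.~Duchi, E.~Hazan, and Y.~Singer.
Adaptive subgradient methods for online learning and stochastic optimization.
\emph{Journal of Machine Learning Research}, 12:2121--2159, 2011.

\bibitem{EneNguyenVladu2021}
A.~Ene, H.~L. Nguyen, and A.~Vladu.
Adaptive gradient methods for constrained convex optimization and variational inequalities.
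In \emph{AAAI}, 2021.

\bibitem{GroveLittlestoneSchuurmans2001}
A.~J. Grove, N.~Littlestone, and D.~Schuurmans.
General convergence results for linear discriminant updates.
\emph{Machine Learning}, 43:173--210, 2001.

\bibitem{GuzmanNemirovski2015}
C.~Guzm\'an and A.~Nemirovski.
On lower complexity bounds for large-scale smooth convex optimization.
\emph{Journal of Complexity}, 31(1):1--14, 2015.

\bibitem{JambulapatiTian2023}
A.~Jambulapati and K.~Tian.
Revisiting area convexity: faster box-simplex games and spectrahedral generalizations.
In \emph{NeurIPS}, 2023.

\bibitem{JiangJinMokhtari2023}
R.~Jiang, Q.~Jin, and A.~Mokhtari.
Online learning guided curvature approximation: a quasi-Newton method with global non-asymptotic superlinear convergence.
In \emph{COLT}, 2023.

\bibitem{KOS2025}
I.~Karmarkar, L.~O'Carroll, and A.~Sidford.
Solving zero-sum games with fewer matrix-vector products.
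In \emph{FOCS}, 2025.

\bibitem{KOS2026}
I.~Karmarkar, L.~O'Carroll, and A.~Sidford.
Solving matrix games with near-optimal matvec complexity.
arXiv preprint, 2026.

\bibitem{KornowskiShamir2025}
G.~Kornowski and O.~Shamir.
The oracle complexity of simplex-based matrix games.
arXiv preprint; preliminary version in \emph{COLT}, 2025.

\bibitem{Krivine1974}
J.-L. Krivine.
Th\'eor\`emes de factorisation dans les espaces r\'eticul\'es.
\emph{S\'eminaire Maurey--Schwartz}, 1973--1974.

\bibitem{MartinezRubioEtAl2026}
D.~Mart\'inez-Rubio, B.~Bullins, C.~Guzm\'an, and M.~Molina.
Near-optimal acceleration for smooth $\ell_p/\ell_q$ nondual convex first-order oracle optimization.
arXiv:2609.21880, 2026.

\bibitem{MonteiroSvaiter2012}
R.~D.~C. Monteiro and B.~F. Svaiter.
Iteration-complexity of a Newton proximal extragradient method for monotone variational inequalities and inclusion problems.
\emph{SIAM Journal on Optimization}, 22(3):914--935, 2012.

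\bibitem{Nemirovski2004}
A.~Nemirovski.
Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems.
\emph{SIAM Journal on Optimization}, 15(1):229--251, 2004.

\bibitem{NemirovskiiNesterov1985}
A.~S. Nemirovskii and Yu.~E. Nesterov.
Optimal methods of smooth convex minimization.
\emph{USSR Computational Mathematics and Mathematical Physics}, 25(2):21--30, 1985.

\bibitem{Nemirovsky1992}
A.~S. Nemirovsky.
Information-based complexity of linear operator equations.
\emph{Journal of Complexity}, 8(2):153--175, 1992.

\bibitem{Nesterov2005}
Yu.~Nesterov.
Smooth minimization of non-smooth functions.
\emph{Mathematical Programming}, 103:127--152, 2005.

\bibitem{Ouyang2026}
Y.~Ouyang.
An $O(1/T^3)$ algorithm for minimizing convex quadratic functions over the $L_1$ ball.
arXiv:2609.10314, 2026.

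\bibitem{OuyangXu2021}
Y.~Ouyang and Y.~Xu.
Lower complexity bounds of first-order methods for convex-concave bilinear saddle-point problems.
\emph{Mathematical Programming}, 185:1--35, 2021.

\bibitem{PelleritiEtAl2026}
N.~Pelleriti, M.~Shiran, D.~Mart\'inez-Rubio, M.~Zimmer, and S.~Pokutta.
Optimal gradient-norm minimization in non-Euclidean H\"older-smooth convex optimization.
arXiv:2609.01122, 2026.

\bibitem{Pisier2012}
G.~Pisier.
Grothendieck's theorem, past and present.
\emph{Bulletin of the American Mathematical Society}, 49(2):237--323, 2012.

\bibitem{RakhlinSridharan2013}
A.~Rakhlin and K.~Sridharan.
Optimization, learning, and games with predictable sequences.
In \emph{NIPS}, 2013.

\bibitem{Sherman2017}
J.~Sherman.
Area-convexity, $\ell_\infty$ regularization, and undirected multicommodity flow.
In \emph{STOC}, 2017.

\bibitem{YangYang2026}
S.~Yang and Y.~Yang.
Optimal parameter-free gradient minimization in $\ell_p$ geometry.
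arXiv:2608.26688, 2026.

\end{thebibliography}

\end{document}
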